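\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[body={14cm,22cm}]{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exa}[thm]{Example}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\mathbb G}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\sk}{{}^*k}
\newcommand{\sA}{{}^*\!\mathcal A}
\newcommand{\m}{\mathfrak m}
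\newcommand{\n}{\mathfrak n}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Brauer--Manin obstruction and small integral points]
{Brauer--Manin obstruction and integral points of small height on homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $X$ be a homogeneous space of a connected linear algebraic group $G$ over a number field $k$. It is now well understood when a model of $X$ has an integral point satisfying prescribed congruences. Suppose that $G$ is semisimple, simply connected and suitably isotropic, and that the stabilizers are connected or finite commutative. Colliot-Th\'el\`ene and Xu (\cite{CTX}, Thms.~3.7 and 4.5) proved that such a point then exists as soon as there is no Brauer--Manin obstruction. Borovoi and Demarche \cite{BD} treated all connected groups $G$, with connected stabilizers. For arbitrary stabilizers the Brauer group does not suffice (Demarche \cite{Dem}), but the \'etale Brauer--Manin obstruction does (Demeio \cite{De}; also Balestrieri when $X(k)\ne\emptyset$). None of these theorems bounds the height of the point.

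The aim of this paper is to supply such a bound. Suppose that $G$ and $X$ are given by equations whose coefficients have height at most $B$, and that $n$ bounds the number of equations, their degrees and the size of the matrices. In the situation of Colliot-Th\'el\`ene and Xu we show that, in the absence of a Brauer--Manin obstruction, there is an integral point $M$ with
$$\Ht(M)\le \bigl(2|D_k|\,B\bigr)^{A},$$
where $D_k$ is the discriminant of $k$. {\it The exponent $A$ depends only on $n$.} It depends neither on $G$, nor on $X$, nor on the degree of $k$. One may also remove any nonempty finite set $S$ of places and impose approximation conditions at the others, archimedean or not. The bound is polynomial in all these data at once (Theorem \ref{main}).

The result extends to all $G$ and all stabilizers, and we determine its exact range when $S$ contains the archimedean places. The invertible functions on $X$ define an integer $\rho(X,S)\ge0$, which vanishes for $G$ semisimple. If $\rho(X,S)=0$, the polynomial bound holds. If $\rho(X,S)>0$, a singly exponential bound holds, and exponential growth does occur on every such $X$ with a rational point (Proposition \ref{sharp}). Both bounds come from Theorem \ref{orbit}, which needs no isotropy condition and which produces a small point in {\it every} orbit of a congruence subgroup. The qualitative theorems quoted above serve to provide an orbit.

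Several earlier results point in this direction. Grunewald and Segal \cite{GS} made the reduction theory of Borel and Harish-Chandra \cite{BHC} algorithmic, and Daw and Orr \cite{DO} obtained polynomial bounds in it for a fixed reductive group. For quadratic forms over $\Z$, polynomial search bounds are due to Dietmann \cite{Di} in the case of one equation, and to Li and Margulis \cite{LM} in the case of the equivalence of two forms. For a fixed semisimple group and certain fixed homogeneous varieties, bounds polynomial in the precision are due to Gorodnik and Nevo \cite{GN} and to Ghosh, Gorodnik and Nevo \cite{GGN}. The closest work is that of Mohammadi, Salehi Golsefidy and Thilmany \cite{MST}, who bound lifts of points of the adelic quotient of a $\Q$-group polynomially in the height of the group. Our Proposition \ref{mixing} is a form of their theorem which is uniform in the number field. As in \cite{LM} and \cite{MST}, it rests on a uniform spectral gap.

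In \S\ref{sec.not} and \S\ref{sec.geom} we fix notation and collect estimates from the geometry of numbers. In \S\ref{sec.poly} we attach to a sequence of number fields a field $K$ and a topological ring $\cP$, made of the numbers and of the ad\`eles of polynomial size. Any geometric construction carried out over $K$ then has polynomial height. In \S\ref{sec.orb} we show that the orbits of stabilizers cannot stay far out in the cusps. The spectral gap enters in \S\ref{sec.simple}, and the main theorems are proved in \S\ref{sec.main}. In \S\ref{sec.quad} they are applied to quadratic forms, and \S\ref{sec.ex} contains lower bounds.

Two questions are left open. The proof is by compactness, so it gives no numerical value for $A$. And we prove nothing when $\rho(X,S)>0$ and $S$ omits an archimedean place.

\section{Notation; heights and approximations}\label{sec.not}

Let $k$ be a number field of degree $d$ and discriminant $D_k$. Minkowski's bound gives $2^d\le 2|D_k|$. The absolute values $|\cdot|_v$ are the normalized ones, so that the product formula holds. On vectors and matrices, $\|\cdot\|_v$ is the maximum of the absolute values of the entries. We let $q_v$ be the order of the residue field if $v$ is finite, and we set $q_v=2$ if $v$ is archimedean. The height of a point $x\in\mathbb P^{r-1}(k)$ with coordinate vector $\xi$ is $\Ht(x)=\prod_v\|\xi\|_v$.

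Let $\cA$ be the ring of ad\`eles. For a finite set $S$ of places we write $\cA=k_S\times\cA^S$. A point of an algebraic group over $k_S$ or $k_v$ is viewed as an adelic point whose other components are $1$. We set
$$\cB=\{a\in\cA:\ |a_v|_v\le1\text{ for all }v\}.$$
The {\it size} of an ad\`ele $a$ is $\|a\|=\prod_v\max(1,|a_v|_v)$. For $a\in k$ this is the height of $a$. The norm of an id\`ele $t$ is $|t|=\prod_v|t_v|_v$. We have
\begin{equation}\label{size}
\|ab\|\le\|a\|\,\|b\|,\qquad \|a+b\|\le2^d\|a\|\,\|b\|,\qquad \|t^{-1}\|=\|t\|/|t|.
\end{equation}

\begin{Def}
Let $r\le n$. Let $G\subset GL_r$ be a connected closed $k$-subgroup which is the zero set of at most $n$ polynomials in the matrix entries. Let $X\subset\mathbb P^{r-1}$ be the locus where forms $F_1,\dots,F_n$ all vanish and forms $E_1,\dots,E_n$ do not all vanish. Assume that $X(\bar k)$ is an orbit of $G(\bar k)$. The pair $(G,X)$ is {\it of type $(n,B)$} if all these polynomials have degree at most $n$ and coefficients in $k$ of size at most $B$.
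\end{Def}

A homogeneous space of a connected linear group has an equivariant embedding in the projective space of a faithful representation. It is therefore of some type $(n,B)$. For $x,y\in X(k_v)$ with coordinate vectors $\xi,\eta$ such that $\|\xi\|_v=\|\eta\|_v=1$, set
$$\delta_v(x)=\max\bigl(1,\ \min_j|E_j(\xi)|_v^{-1}\bigr),\qquad \dist_v(x,y)=\max_{j,l}|\xi_j\eta_l-\xi_l\eta_j|_v .$$
The function $\delta_v$ measures the denominator of $x$. For instance, if $X$ is closed in the affine space $\xi_1\neq0$ and each $E_j$ is $\xi_1$, then $\delta_v(x)=\max(1,\|x\|_v)$ in affine coordinates. A family $\{M_v\}$ is adelic if and only if $\delta_v(M_v)=1$ for all but finitely many $v$. The function $\dist_v$ is an ultrametric for $v$ finite. For $v$ archimedean it satisfies the ultrametric inequality up to a factor $9$.

Let $S$ be a nonempty finite set of places. A {\it precision} is a family $\eps=(\eps_v)_{v\notin S}$ with $\eps_v\in|k_v^*|_v$ and $\eps_v\le1$, all but finitely many $\eps_v$ being $1$.

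\begin{Def}
Let $\{M_v\}\in X(\cA^S)$. A point $M\in X(k)$ is an {\it $\eps$-approximation} of $\{M_v\}$ if $\dist_v(M,M_v)\le\eps_v$ whenever $\eps_v<1$, and $\delta_v(M)=\delta_v(M_v)$ for all finite $v\notin S$. We set
\begin{equation}\label{R}
R(\{M_v\},\eps)=2|D_k|\,B\ \prod_{v\in S}q_v\ \prod_{v\notin S}\frac{\delta_v(M_v)}{\eps_v}.
\end{equation}
\end{Def}

As $\eps$ varies, these conditions describe a basis of neighbourhoods of $\{M_v\}$ in $X(\cA^S)$. So they account for integrality on an arbitrary model.

Finally, let $X$ be a homogeneous space of a connected linear group $G$ over any field of characteristic zero. Write $G=U\rtimes G^{\rm red}$ with $U$ unipotent and $G^{\rm red}$ reductive. Let $G^{\rm sc}$ be the simply connected cover of the derived group of $G^{\rm red}$, and set
\begin{equation}\label{NZ}
N=U\rtimes G^{\rm sc},\qquad Z=N\backslash X .
\end{equation}
For the existence of such quotients, see \cite{Bo}, Lemma 3.1. The variety $Z$ is a torsor under a torus $T_X$. By Rosenlicht's lemma the character group of $T_X$ is $\bar k[X]^*/\bar k^*$. Over a number field we set
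$$\rho(X,S)=\sum_{v\in S}\rk_{k_v}T_X-\rk_kT_X\ \ge0 .$$
This is zero if $\bar k[X]^*=\bar k^*$, and in particular if $G$ is semisimple.

\section{Geometry of numbers with constants independent of the field}\label{sec.geom}

\begin{lem}\label{cover}
If $t$ is an id\`ele with $|t|\ge2^{13d}|D_k|$, then $\cA=k+t\cB$.
\end{lem}
\begin{proof}
Let $\mathfrak a$ be the fractional ideal defined by the finite part of $t$. Let $\mathcal L=t_\infty^{-1}\mathfrak a\subset k\otimes\R=\R^d$, where $\mathbb C$ is identified with $\R^2$. By the Chinese remainder theorem, it is enough to show that $\R^d=\mathcal L+[-\frac12,\frac12]^d$.

Let $\mathfrak d$ be the different. The dual lattice $\mathcal L'$ is obtained from $t_\infty\mathfrak a^{-1}\mathfrak d^{-1}$ by applying $z\mapsto2\bar z$ at the complex places. Set $P(\xi)=\prod_{j=1}^d\max(1,|\xi_j|)$. For nonzero $\xi\in\mathcal L'$ we have
$$2^dP(\xi)^2\ge\prod_{v\mid\infty}|\xi_v|_v\ge|t|/|D_k|,$$
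so $P(\xi)\ge2^{6d}$. In particular, each translate of $[0,1)^d$ contains at most one point of $\mathcal L'$. Hence
$$\sum_{0\ne\xi\in\mathcal L'}P(\xi)^{-2}\le2^{-3d}\sum_{\xi\in\mathcal L'}P(\xi)^{-3/2}\le2^{-3d}\bigl(2+2\zeta(3/2)\bigr)^d<1 .$$
The function $f(x)=\prod_j2\max(0,1-2|x_j|)$ is supported in the cube, and it satisfies $\hat f(0)=1$ and $|\hat f|\le P^{-2}$. By Poisson summation, $\sum_{\lambda\in\mathcal L}f(x+\lambda)>0$ for every $x$.
\end{proof}

\begin{lem}[Minkowski, Bombieri--Vaaler]\label{mink}
{\rm(i)} If $|t|\ge|D_k|^{1/2}$, then $t\cB$ meets $k^*$.

{\rm(ii)} For $g\in GL_r(\cA)$ there is a basis $\xi_1,\dots,\xi_r$ of $k^r$ such that
$$\prod_j\prod_v\|g_v\xi_j\|_v\le|D_k|^{r/2}\,|\det g| .$$
\end{lem}
\begin{proof}
Normalize volumes so that $\cA/k$ has volume $1$. By \cite{BV}, Thm.~3, the successive minima of an adelic convex body of volume $V$ satisfy $(\lambda_1\cdots\lambda_r)^dV\le2^{dr}$. The body $g^{-1}\cB^r$ has volume at least $2^{dr}|D_k|^{-r/2}|\det g|^{-1}$. This gives (ii), and it gives (i) for $r=1$ and $g=t^{-1}$.
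\end{proof}

The next lemma is needed only for the exponential bound.

\begin{lem}\label{dirichlet}
Let $S$ contain the archimedean places, let $\m$ be a nonzero ideal of $O_S$, and let $R\ge2|D_k|\,{\rm N}\m\prod_{v\in S}q_v$. For each $t\in k_S^*$ with $|t|=1$, there is $c\in O_S^*$ with $c\equiv1\bmod\m$ and $\log\|t/c\|\le R^4$.
\end{lem}
\begin{proof}
Let $\Gamma$ be the group of $S$-units congruent to $1$ modulo $\m$. It maps to the group $J$ of elements of norm $1$ in $k_S^*$. Fix an archimedean place $w$. The symmetric set $\Delta=\{u\in J:\|u\|\le R\}$ generates $J$, because any $u_v$ with $v\neq w$ and $1\le|u_v|_v\le q_v$ can be completed at $w$ to an element of $\Delta$. Choose $t'\in t\Gamma\subset J$ which is a product of the least possible number $\ell$ of elements of $\Delta$. Let $1=t_0,t_1,\dots,t_\ell=t'$ be the partial products.

Take $\sigma\in k_w^*$ with $|\sigma|_w=|D_k|^{1/2}$. By Lemma \ref{mink} there is $c_j\in k^*\cap\sigma t_j\cB$. Then $\|t_j/c_j\|=\|c_j/t_j\|\le|D_k|^{1/2}$, so $c_jO_S$ is an integral ideal of norm at most $|D_k|^{1/2}$. There are at most $\zeta_k(2)|D_k|\le R^2$ such ideals. Hence the $c_j$ lie in at most $R^3$ cosets of $\Gamma$.

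Suppose that $j<j'$ and $c_j/c_{j'}\in\Gamma$. The element $(t_{j'}/t_j)(c_j/c_{j'})$ of $J$ has size at most $|D_k|$, so it lies in $\Delta$. The minimality of $\ell$ forces $j'=j+1$. Therefore $\ell\le2R^3$, and $\log\|t'\|\le2R^3\log R\le R^4$.
\end{proof}

\section{Numbers and ad\`eles of polynomial size}\label{sec.poly}

The use of ultraproducts to obtain uniform bounds is classical, see \cite{DS}. From here up to Proposition \ref{key} we are given, for each $i\in\mathbb N$, a number field $k_i$, a nonempty finite set $S_i$ of its places, and a real number
$$R_i\ge2|D_{k_i}|\prod_{v\in S_i}q_v .$$
We fix a nonprincipal ultrafilter on $\mathbb N$, and ``almost all $i$'' refers to it. We usually drop the index $i$. Thus $y\le R^{O(1)}$ means that there is a constant $C$ with $y_i\le R_i^C$ for almost all $i$, and a place $w\in S$ is a sequence of places $w_i\in S_i$. The ultraproducts are denoted by $\sk$, $\sk_w$ and $\sA=\sk_S\times\sA^S$. We set
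$$\cP=\{a\in\sA:\ \|a\|\le R^{O(1)}\},\qquad K=\cP\cap\sk .$$
Since $2^d\le R$, formula \eqref{size} shows that $\cP$ is a ring and that $K$ is a field. It also shows that an id\`ele $t\in\cP$ with $|t|^{-1}\le R^{O(1)}$ lies in $\cP^*$. We have $\cP=\cP_S\times\cP^S$, and the factor $\cP_w$ at a place $w\in S$ is a valuation ring of $\sk_w$.

The sets $t\cB$ with $t\in\cP^*$ cover $\cP$. They form a basis of neighbourhoods of $0$ for a ring topology on $\cP$. For an affine $K$-variety $Y$, the sets $Y(\cP)$ and $Y(\cP^S)$ thus carry topologies for which $K$-morphisms are continuous.

\begin{lem}\label{basic}
{\rm(i)} The field $K$ is algebraically closed in $\sk$ and discrete in $\cP$.

{\rm(ii)} Let $U$ be a unipotent $K$-group. Then $U(K)$ is dense in $U(\cP^S)$, and $U(\sA)=U(\cP)\,U(\sk)$.

{\rm(iii)} Let $T\subset GL_r$ be the diagonal torus and let $w\in S$. Then
$$GL_r(\sA)=GL_r(\cP)\,T(\sk_w)\,GL_r(\sk).$$
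\end{lem}
\begin{proof}
(i) The size of a root of a monic polynomial is at most $2^d$ times the product of the sizes of the coefficients. Discreteness follows from the product formula.

(ii) Any $t\in\cP^*$ can be modified at one place of $S$, within $\cP^*$, so that Lemma \ref{cover} applies. Then $\sA=\sk+t\cB$ and $\cP=K+t\cB$. This settles the case $U=\G_a$. In general $U$ is an affine space, which gives the density. The second assertion follows by induction on $\dim U$, on dividing by a central $\G_a$; the quotient map has a section as a map of varieties.

(iii) Given $g$, let $\gamma$ be the matrix whose columns are the $\xi_j$ of Lemma \ref{mink}. Choose id\`eles $t_j$ with $|t_{j,v}|_v=\|g_v\xi_j\|_v$. The matrix $b=g\gamma\diag(t_j)^{-1}$ has its entries in $\cB$, and $|\det b|\ge|D_k|^{-r/2}$. So $b\in GL_r(\cP)$. It remains to decompose an id\`ele $t$. Choose $a\in\sk_w^*$ with $|D_k|^{1/2}\le|t/a|\le q_w|D_k|^{1/2}$, and then $c\in\sk^*\cap(t/a)\cB$. The id\`ele $ac/t$ lies in $\cB$ and has norm at least $R^{-1}$, so it lies in $\cP^*$.
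\end{proof}

We shall use the following three observations without further comment.

\smallskip
{\it Points.} For a $K$-variety $Y$, the map $Y(\cP)\to Y(\sA)$ is injective. For a closed subvariety $Y'$ we have $Y'(\cP)=Y(\cP)\cap Y'(\sA)$. The same holds for $\cP^S$. If $Y$ is affine, then $Y(\cP)\cap Y(\sk)=Y(K)$.

\smallskip
{\it Specialization.} Finitely many $K$-varieties and morphisms between them have models over a finitely generated ring $\Lambda\subset K$. For almost all $i$ there is a homomorphism $\Lambda\to k_i$, and a given nonzero element of $\Lambda$ has nonzero image for almost all $i$. We thus obtain $k_i$-varieties and morphisms, and a constructible property holds over $K$ if and only if it holds for almost all $i$. Call a finite place $v$ {\it good} if $\Lambda$ maps into $O_v$, and call all other places {\it bad}. The generators of $\Lambda$ lie in $\cP$, so $\prod_{v\text{ bad}}q_v\le R^{O(1)}$.

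\smallskip
{\it Finite extensions.} Let $K'=K(\theta)$ be a finite extension. The minimal polynomial of $\theta$ stays irreducible over $\sk$, so it defines number fields $k'_i\supset k_i$. Lemma \ref{mink} (i) provides a common denominator in $K^*$ for its coefficients, so we may take the $\theta_i$ integral. Its discriminant lies in $K^*$, whence $|D_{k'}|\le R^{O(1)}$. The topological ring of ad\`eles of polynomial size of the fields $k'_i$ is $\cP\otimes_KK'$. Indeed, the elements of $K'$ have polynomial size, and the coordinates of an ad\`ele in a basis of $K'/K$ are the traces of its products with the dual basis.

\section{Orbits over local fields and over the ad\`eles}\label{sec.orb}

A reductive stabilizer is not assumed to be connected. Recall that a homogeneous space with reductive geometric stabilizers is affine, and hence is a closed orbit in some representation.

\begin{lem}\label{levi}
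Let $X$ be a homogeneous space of a connected linear group $G$ over a field of characteristic zero. There is a tower $X'=X_e\to\dots\to X_0=X$ of homogeneous spaces of $G$ such that each map is an equivariant torsor under a vector bundle and $X'$ has reductive geometric stabilizers.
\end{lem}
\begin{proof}
For a geometric point $x$, let $\n_x$ be the Lie algebra of the unipotent radical of its stabilizer. Suppose that $\n_x\ne0$. It suffices to construct one step $X_1\to X$ with $\dim X_1>\dim X$, since the dimensions are bounded by $\dim G$.

All bundles will be $G$-linearized and defined over the ground field. For a vector bundle $\mathcal E$, the subspaces $\n_x\mathcal E_x$ form a Galois-stable subbundle $\n\mathcal E$, which is proper if $\mathcal E\neq0$. Let $\mathcal F$ be the trivial bundle attached to a faithful representation of $G$. Then $\n\mathcal F\ne0$. This subbundle has no complement, for otherwise $\n\mathcal F=\n(\n\mathcal F)$. So there exists a nonsplit extension
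$$0\to\mathcal W\to\mathcal E\to O_X\to0,$$
for instance with $\mathcal W=\mathcal Hom(\mathcal F/\n\mathcal F,\n\mathcal F)$. Choose one with $\mathcal W$ of least rank.

Then $\mathcal W$ has no proper nonzero subbundle $\mathcal W'$. Otherwise $\mathcal E/\mathcal W'$ would split, so $\mathcal E$ would contain an extension of $O_X$ by $\mathcal W'$, which would split too. In particular $\n\mathcal W=0$. If $\n\mathcal E$ were zero, the stabilizer would act on $\mathcal E_x$ through a reductive group. The extension would then split over the algebraic closure, hence over the ground field. So $\n\mathcal E=\mathcal W$.

Let $X_1\subset\mathcal E$ be the inverse image of the section $1$. It is a torsor under $\mathcal W$. For $y\in X_1$ above $x$ we have $\exp(\n_x)y=y+\n_xy=y+\mathcal W_x$. Thus $X_1$ is homogeneous.
\end{proof}

\begin{prop}\label{local}
Let $G$ be a connected reductive $K$-group and $V$ a representation of $G$. Let $Y\subset V$ be a closed $G$-stable subvariety with finitely many geometric orbits.

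{\rm(i)} We have $Y(\sk_S)=G(\sk_S)\,Y(\cP_S)$.

{\rm(ii)} If $G$ is anisotropic over $k_v$ for all $v\in S$, then $Y(\sk_S)=Y(\cP_S)$.
\end{prop}
\begin{proof}
Fix a basis of $V$ and a countable field of definition $K_0=\{\alpha_1,\alpha_2,\dots\}\subset K$ for the data. Set
$$c_{v,m}=\Bigl(q_v\prod_{j\le m}\max(1,|\alpha_j|_v)\Bigr)^m .$$
For fixed $m$ we have $\prod_{v\in S}c_{v,m}\le R^{O(1)}$. Let $\eta\in Y(\sk_S)$. In case (i), move each $\eta_v$ in its $G(k_v)$-orbit so that $\max(1,\|\eta_v\|_v)$ is at most twice its infimum on the orbit. In both cases we claim that $\eta\in Y(\cP_S)$.

Suppose not. Then for each $m$ and almost all $i$, some $v\in S_i$ satisfies $\|\eta_v\|_v>c_{v,m}$. Let $w_i$ be a place for which this holds with $m$ as large as possible. Then $\eta_w$ has a coordinate outside
$$\mathcal V=\{a\in\sk_w:\ |a|_w\le c_{w,m}\text{ for some }m\in\mathbb N\}.$$
This is a valuation ring containing $K_0$. It is henselian. Indeed, for $w$ finite it is a coarsening of a henselian valuation ring, for $w$ real it is a convex subring of a real closed field, and for $w$ complex the field is algebraically closed. Its value group is divisible, because any positive real number is within a factor $q_w$ of an element of $|k_w^*|_w$. Let $\m$ be its maximal ideal, and let $\kappa\supset K_0$ be a maximal subfield of $\mathcal V$. By Hensel's lemma, $\mathcal V=\kappa\oplus\m$. Dividing by a largest coordinate $s$, we write
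$$\eta_w=s(\eta_0+\eta_1),\qquad s^{-1}\in\m,\quad 0\ne\eta_0\in V(\kappa),\quad\eta_1\in\m V(\mathcal V).$$

Let $f\in K_0[V]^G$ be homogeneous of positive degree. It takes finitely many values on $Y$. So $f(\eta_w)$ is algebraic over $K_0$ and lies in $\mathcal V$, which gives $f(\eta_0)=0$. Thus $0$ lies in the closure of the orbit of $\eta_0$. By the Hilbert--Mumford criterion over a perfect field (Kempf \cite{Ke}, \S4), there is a cocharacter $\lambda$ of $G$ over $\kappa$ with $\lim_{y\to0}\lambda(y)\eta_0=0$. In particular $G$ is isotropic over $\sk_w$, which is a contradiction in case (ii).

The entries of $\lambda(y)$ on $V$ are Laurent polynomials over $\kappa$, with poles of order at most $e$, say. By divisibility there is a nonzero $y\in\m$ with $y^{-e}\eta_1\in\m V(\mathcal V)$. Then $\lambda(y)\eta_w\in s\,\m V(\mathcal V)$, so $\|\lambda(y)\eta_w\|_w<\|\eta_w\|_w/4$. This is a contradiction in case (i).
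\end{proof}

The next proposition is the main geometric step. The use of weight components in its proof goes back to \cite{BHC}, \S5.

\begin{prop}\label{nondiv}
Let $L$ be a product of general linear groups and $G\subset L$ a connected $K$-subgroup. Let $X$ be a homogeneous space of $G$ over $K$ with reductive geometric stabilizers. Let $x\in X(\sk)$ and $g\in G(\sA)$ satisfy $gx\in X(\cP)$. Then for any $w\in S$ there is $h\in G(\sk_w)$ such that
$$hx=x\qquad\text{and}\qquad gh\in L(\cP)\,L(\sk).$$
\end{prop}
\begin{proof}
The contracted product $Y=L\times^GX$ is a homogeneous space of $L$ which contains $X$, and the stabilizer in $L$ of a point of $X$ lies in $G$. Embed $Y$ as a closed orbit in a representation $V$ of $L$. Let $T$ be the diagonal torus of $L$. By Lemma \ref{basic} (iii), write $g=ba\gamma$ with $b\in L(\cP)$, $a\in T(\sk_w)$ and $\gamma\in L(\sk)$. Set $\xi=\gamma x\in Y(\sk)$. Then $a\xi\in V(\cP)$.

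Call a character $\chi$ of $T$ {\it neutral} if $\chi(a)\in\cP^*$, and {\it small} if $|\chi(a)|_w\le R^{-m}$ for every $m\in\mathbb N$. The neutral characters form a saturated subgroup, so their common kernel $T'$ is a torus. Write $T=T''\times T'$. The component of $a$ in $T''$ lies in $T(\cP)$, and we absorb it into $b$. Thus we may assume that $a\in T'(\sk_w)$.

Take a $K$-basis of $V$ consisting of weight vectors, and let $\xi_j\neq0$ be a coordinate of $\xi$, of weight $\chi$. The product formula gives
$$|\chi(a)|_w=|\chi(a)\xi_j|\le\|\chi(a)\xi_j\|\le R^{O(1)} .$$
So every weight occurring in $\xi$ is neutral or small. A nonempty sum of small characters is never neutral. By Gordan's theorem there is therefore a cocharacter $\lambda$ of $T'$ which is positive on the small weights occurring in $\xi$. The limit $\xi^0=\lim_{y\to0}\lambda(y)\xi$ exists and is the sum of the neutral components of $\xi$. It is fixed by $T'$. It lies in $Y(\sk)$, because $Y$ is closed.

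Let $U\subset L$ be the unipotent $K$-group of elements contracted to $1$ by $\lambda$. We claim that $\xi=u\xi^0$ for some $u\in U(\sk)$ (compare \cite{BMRT}, Thm.~3.3). Let $V^+$ be the part of $V$ of positive weight for $\lambda$, and let $Y^+=Y\cap(\xi^0+V^+)$. Each geometric component of $Y^+$ is closed and stable under $\lambda$, so it contains $\xi^0$. The tangent space of $Y^+$ at $\xi^0$ lies in the positive part of ${\rm Lie}(L)\xi^0$, which is ${\rm Lie}(U)\xi^0$. Now $Y^+$ contains the orbit $U\xi^0$, which is closed because $U$ is unipotent. So $Y^+$ is smooth at $\xi^0$ and equals $U\xi^0$. The transporter from $\xi^0$ to $\xi$ in $U$ is thus a torsor under a unipotent group, and it has a $\sk$-point. This proves the claim.

The element $h'=ua^{-1}u^{-1}$ lies in $L(\sk_w)$ and fixes $\xi$. By Lemma \ref{basic} (ii),
$$ah'=(aua^{-1})u^{-1}\in U(\sA)=U(\cP)\,U(\sk).$$
Set $h=\gamma^{-1}h'\gamma$. It fixes $x$, so it lies in $G(\sk_w)$. Moreover $gh=b(ah')\gamma$ lies in $L(\cP)L(\sk)$.
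\end{proof}

\section{Strong approximation with polynomial bounds for almost simple groups}\label{sec.simple}

We need two deep results. The first is that a semisimple simply connected group has Tamagawa number $1$ (Langlands, Lai, Kottwitz \cite{Ko}, Chernousov). The second is the uniform version of property $(\tau)$.

\begin{thm}[Clozel, Oh]\label{tau}
Let $G$ be an absolutely almost simple, simply connected group over a number field $k$, isotropic at a place $w$. Let $\pi$ be the representation of $G(k_w)$ on the functions of mean zero in $L^2(G(\cA)/G(k))$. Then $\pi^{\otimes m}$ is tempered for an even integer $m>0$ which depends only on $\dim G$.
\end{thm}
\begin{proof}
This comes from \cite{Cl} and \cite{Oh}, in the form given in \cite{GMO}, Thm.~1.11; see also \cite{EMMV}, \S4. The matrix coefficients of a dense set of vectors are bounded there by constant multiples of $\xi_w^{1/2}$, where $\xi_w$ is Oh's function. This function is given explicitly in terms of the relative roots (\cite{GMO}, \S3.1). It lies in $L^p(G(k_w))$ for some $p$ depending only on the relative root system and its multiplicities. For $m\ge p$ the representation $\pi^{\otimes m}$ then has a dense set of vectors with square-integrable coefficients, so it is tempered (\cite{CHH}, Thm.~1).
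\end{proof}

Now let $G\subset SL_r$ be a semisimple simply connected $K$-group. For $t\in\cP^*\cap\cB$, let $W_t$ be the set of adelic points $g$ of $G$ with $g-1\in t\Mat_r(\cB)$. These sets form a basis of neighbourhoods of $1$ in $G(\cP)$. For each $i$, the set $W_t$ is compact in $G(\cA)$, and we let $\tau(W_t)$ be its Tamagawa measure.

\begin{lem}\label{volume}
We have $\tau(W_t)^{-1}\le R^{O(1)}$.
\end{lem}
\begin{proof}
Let $Y_1,\dots,Y_e$ be a $K$-basis of ${\rm Lie}(G)$, and let $\omega$ be the invariant top form with value $1$ on this basis. Then $\tau=|D_k|^{-e/2}\prod_v|\omega|_v$, where $O_v$ has measure $1$. Choose $\Lambda$ so that $G$ extends to a semisimple closed subgroup scheme of $SL_{r,\Lambda}$ whose Lie algebra has basis $Y_1,\dots,Y_e$. Let $\Sigma$ consist of the bad places and of the places with $|t_v|_v<1$. Then $\prod_{v\in\Sigma}q_v\le R^{O(1)}$.

For $v\notin\Sigma$ the local factor is $q_v^{-e}\,\#G(\mathbb F_v)$. By Steinberg's order formula, this is at least $(1-q_v^{-2})^r$. The product of these factors is at least $\zeta_k(2)^{-r}\ge2^{-dr}$.

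For $v\in\Sigma$, choose $\beta_v\in k_v^*$ with $|\beta_v|_v=\max(1,\|Y_1\|_v,\dots,\|Y_e\|_v)$. Let $\sigma_v=p^2$ if $v$ lies above the prime $p$. If $v$ is archimedean, let $\sigma_v$ be a small positive constant depending only on $r$. Set $s_v=\sigma_vt_v/\beta_v$. On the polydisc $|y_j|_v\le|s_v|_v$, the map $y\mapsto\exp Y$, where $Y=\sum y_jY_j$, is injective and takes its values in the $v$-component of $W_t$. Its Jacobian is $\det\bigl((1-e^{-{\rm ad}Y})/{\rm ad}Y\bigr)$. This has absolute value $1$ for $v$ finite and at least $1/2$ for $v$ archimedean. So the local factor is at least $|s_v|_v^e/2$.

Finally $\prod|p|_v^{-1}\le|D_k|\prod q_v$, both products being over the finite $v\in\Sigma$. This holds because the exponent of the different at $v$ is at least the ramification index minus one. Hence $\prod_{v\in\Sigma}2|s_v|_v^{-e}\le R^{O(1)}$.
\end{proof}

\begin{prop}\label{mixing}
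Assume that $G$ is almost $K$-simple and isotropic over $k_w$ for some $w\in S$. Let $g\in G(\sA)$ lie in $GL_r(\cP)\,GL_r(\sk)$. Then for each neighbourhood $W$ of $1$ in $G(\cP^S)$ we have
$$g\in\bigl(G(\cP_S)\times W\bigr)\,G(\sk).$$
\end{prop}
\begin{proof}
Write $g=b\gamma$ with $b\in GL_r(\cP)$ and $\gamma\in GL_r(\sk)$. Since $K$ is discrete in $\cP$, we can choose $t$ so that $W_t^{-1}W_t$ and $b^{-1}W_t^{-1}W_tb$ meet $GL_r(\sk)$ only in $1$. We also require that $W_t^{-1}W_t$ project into $W$. For almost all $i$, the sets $W_tg$ and $W_t$ then inject into $G(\cA)/G(k)$, which has total measure $1$. Their images $C_1$ and $C_2$ both have measure $\theta=\tau(W_t)$.

We next construct a small $SL_2$ in $G$ at $w$. Write $G=R_{K'/K}G'$ with $G'$ absolutely almost simple. Then $G(k_w)$ has a noncompact factor $G'(k'_{w'})$. By the Jacobson--Morozov theorem, the Lie algebra of this factor contains a nonzero $\mathfrak{sl}_2$-triple. The triples satisfying the relations of $\mathfrak{sl}_2$ form a closed subvariety of ${\rm Lie}(G)^3$ with finitely many geometric orbits. By Proposition \ref{local} we may conjugate our triple so that its entries lie in $\cP_w$. It still lies in the same factor. Let $\phi:SL_2(k_w)\to G'(k'_{w'})$ be the corresponding homomorphism. The group $SL_2(\cP_w)$ is generated by elementary matrices, and $\phi$ sends these to exponentials of nilpotent matrices over $\cP_w$. So $\phi(SL_2(\cP_w))\subset G(\cP_w)$.

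Let $\pi$ and $m$ be given by Theorem \ref{tau} for $G'$ and $w'$. As $\phi$ is proper, $(\pi\circ\phi)^{\otimes m}$ is tempered. Let $\mathsf C$ be the standard maximal compact subgroup of $SL_2(k_w)$. For $|y|_w\ge1$, let $\mu$ be the bi-$\mathsf C$-invariant probability measure on $\mathsf C\diag(y,y^{-1})\mathsf C$. In a tempered representation, $\mu$ has norm at most the value of the Harish-Chandra function at $\diag(y,y^{-1})$ (\cite{CHH}, Thm.~2). This value is at most $c|y|_w^{-1/2}$, with $c$ an absolute constant. Indeed, for $w$ finite and $|y|_w=q_w^j$ it is at most $(2j+1)q_w^{-j}$, and there are only two archimedean fields. For real unit vectors $f_1,f_2$, Jensen's inequality gives, as in \cite{Ne},
$$\Bigl(\int\langle\pi(\phi(s))f_1,f_2\rangle\,d\mu(s)\Bigr)^m\le\int\langle\pi(\phi(s))f_1,f_2\rangle^m\,d\mu(s)\le c|y|_w^{-1/2}.$$
The functions $1_{C_j}-\theta$ have mean zero and norm at most $\theta^{1/2}$. We obtain
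$$\int\tau\bigl(\phi(s)C_1\cap C_2\bigr)\,d\mu(s)\ \ge\ \theta^2-\theta\,\bigl(c|y|_w^{-1/2}\bigr)^{1/m}.$$
By Lemma \ref{volume} and the inequality $q_w\le R$, the right-hand side is positive for some $y$ with $|y|_w\le R^{O(1)}$. So there are $s\in SL_2(\cP_w)$, $g_1,g_2\in W_t$ and $\gamma'\in G(\sk)$ with $\phi(s)g_1g=g_2\gamma'$. The element $g_1^{-1}\phi(s)^{-1}g_2$ lies in $G(\cP_S)\times W$.
\end{proof}

\section{The Brauer--Manin obstruction and small integral points of homogeneous spaces}\label{sec.main}

\begin{prop}\label{key}
Let $G$ be a semidirect product of a unipotent $K$-group by a semisimple simply connected $K$-group. Let $X$ be a homogeneous space of $G$ over $K$, and let $x\in X(\sk)\cap X(\cP^S)$. Then each neighbourhood of $1$ in $G(\cP^S)$ contains an element $\gamma\in G(\sk)$ such that $\gamma x\in X(K)$.
\end{prop}
\begin{proof}
Suppose that $G=G_1\rtimes G_2$ and that the statement holds for $G_1$ and $G_2$. Apply it to $G_2$ acting on $G_1\backslash X$. We get $\gamma_2$ close to $1$ such that $\gamma_2x$ lies above a $K$-point of $G_1\backslash X$. The fibre over this point is closed in $X$ and is a homogeneous space of $G_1$ over $K$. Applying the statement to this fibre proves it for $G$. So we may assume that $G$ is unipotent or almost $K$-simple.

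Let $X'\to X$ be given by Lemma \ref{levi}, and embed $X'$ as a closed subvariety of an affine space. A torsor under a vector bundle over an affine scheme is trivial, so $x$ lifts to a point $y\in X'(\cP^S)$. The fibre of $X'$ over $x$ is an affine space (Quillen--Suslin). For each $i$, ordinary strong approximation off $S_i$ gives a rational point $x'_i$ of this fibre such that $\|x'_i-y_i\|_v\le1$ for all $v\notin S_i$. Then $x'\in X'(\sk)\cap X'(\cP^S)$, and it is enough to treat $x'$. So we may assume that $X$ has reductive geometric stabilizers, and hence is a closed orbit in a representation.

If $G$ is unipotent, then $X$ is now a torsor, so $X\simeq G$. By Lemma \ref{basic} (ii) there is $x_0\in G(K)$ close to $x$ in $G(\cP^S)$, and we take $\gamma=x_0x^{-1}$.

If $G$ is almost simple and anisotropic at all $v\in S$, then $x\in X(\cP_S)$ by Proposition \ref{local} (ii). So $x\in X(K)$, and we take $\gamma=1$.

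There remains the case where $G\subset SL_r$ is almost simple and isotropic at some $w\in S$. By Proposition \ref{local} (i) there is $g\in G(\sk_S)$ with $gx\in X(\cP)$. Replacing $g$ by the element $gh$ of Proposition \ref{nondiv}, we may also assume that $g\in GL_r(\cP)GL_r(\sk)$. By Proposition \ref{mixing} we have $g=b\gamma$, where $\gamma\in G(\sk)$ and $b\in G(\cP)$ is as close to $1$ outside $S$ as we wish. Outside $S$ we have $g=1$, so $\gamma=b^{-1}$ is close to $1$ there. Finally $\gamma x=b^{-1}gx$ lies in $X(\cP)\cap X(\sk)=X(K)$.
\end{proof}

We now return to a single number field.

\begin{thm}\label{orbit}
For each $n$ there is a constant $A$ with the following property. Let $k$ be a number field, $S$ a nonempty finite set of places, and $(G,X)$ a pair of type $(n,B)$ over $k$. Let $x\in X(k)$, let $\eps$ be a precision, and let $R=R(x,\eps)$ be as in \eqref{R}. In each of the two cases below there is $\gamma\in G(k)$ such that $\|\gamma-1\|_v\le\eps_v$ for all $v\notin S$, the point $\gamma x$ is an $\eps$-approximation of $x$, and the stated bound holds.

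{\rm(a)} If $\rho(X,S)=0$, then $\Ht(\gamma x)\le R^A$.

{\rm(b)} If $S$ contains the archimedean places, then $\log\Ht(\gamma x)\le R^A$.
\end{thm}
\begin{proof}
Suppose that (a), or (b), fails. For each $i$ take a counterexample with $A=i$, and form $K$ and $\cP$ from the resulting $k_i,S_i,R_i$. For almost all $i$, the integer $r$ and the degrees of the polynomials are constant. The coefficients lie in $K$. So the polynomials define a connected $K$-group $G$ and a homogeneous space $X$ over $K$, which specialize to the given ones.

At each $v\notin S$, scale the coordinates of $x$ so that a largest one is $1$. We get a unimodular vector $\xi$ over $\cP^S$. At each such place some $E_j(\xi)$ has an inverse of absolute value at most $\delta_v(x)$. So the $E_j(\xi)$ generate the unit ideal of $\cP^S$, and $x\in X(\sk)\cap X(\cP^S)$.

We claim that every $\gamma\in G(\sk)$ close enough to $1$ in $G(\cP^S)$ satisfies all the requirements other than the height bound. Spread out $G$, $X$ and the action over a ring $\Lambda$ containing the coefficients. Ask that $\gamma^{\pm1}-1\in t\Mat_r(\cB)$ outside $S$, where $t\in\cP^*$ is subject to three conditions.
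\begin{itemize}
\item For all $v\notin S$ we have $|t_v|_v\le\eps_v$.
\item For $v\notin S$ archimedean, $|t_v|_v/\eps_v$ is a small constant depending on $r$.
\item For $v\notin S$ finite, and either bad or with $\delta_v(x)>1$, we have $|t_v|_v<(e_v\delta_v(x))^{-1}$. Here $e_v$ is the maximum of $1$ and of the absolute values of the coefficients of the $E_j$.
\end{itemize}
Such a $t$ exists, because the places in the third condition satisfy $\prod q_v\le R^{O(1)}$. The conditions on $\dist_v$ then hold. At the places in the third condition we have $\|\gamma\xi\|_v=1$ and $|E_j(\gamma\xi)-E_j(\xi)|_v<\delta_v(x)^{-1}$, so $\delta_v(\gamma x)=\delta_v(x)$. At the other finite places outside $S$, both $\gamma$ and $x$ are $O_v$-points of the models, so $\delta_v(\gamma x)=1$. This proves the claim.

Let $N$, $Z$ and $T_X$ be as in \eqref{NZ}, over $K$. Let $z\in Z(\sk)\cap Z(\cP^S)$ be the image of $x$.

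(a) We show that $z\in Z(K)$. Let $T_a\subset T_X$ be the maximal $K$-anisotropic subtorus, so that $T_a\backslash Z\simeq\G_m^l$ for some $l$. By Lemma \ref{basic} (i), $T_a$ stays anisotropic over $\sk$. Hence
$$0=\rho(X,S)=(\#S-1)\,l+\sum_{v\in S}\rk_{k_v}T_a .$$
The coordinates of the image of $z$ in $\G_m^l$ lie in $\sk^*\cap(\cP^S)^*$. If $l>0$, then $S$ is a single place, and the product formula shows that they lie in $K$. So $z$ lies on a fibre which is a $T_a$-torsor over $K$. As $T_a$ is anisotropic at all $v\in S$, Proposition \ref{local} (ii) gives $z\in Z(K)$.

The fibre of $X$ over $z$ is a homogeneous space of $N$ over $K$. Proposition \ref{key} gives $\gamma$ close to $1$ with $\gamma x\in X(K)$. Thus $\Ht(\gamma x)\le R^{O(1)}$, which contradicts the choice of the counterexamples.

(b) Choose a torus $Q=\prod_jR_{K_j/K}\G_m$ which surjects onto the connected centre of $G^{\rm red}$. Then $Z$ is a homogeneous space of $Q$, with reductive stabilizers. Embed $Q$ in $L=\prod_jGL_K(K_j)$, and let $w$ be an archimedean place. By Propositions \ref{local} and \ref{nondiv} there is $g=(g_j)\in Q(\sk_S)$ with $gz\in Z(\cP)$ and $g\in L(\cP)L(\sk)$. The norm of the id\`ele $g_j$ is $|\det g_j|$, so it and its inverse are at most $R^{O(1)}$. Multiplying $g_j$ by a scalar in $\cP_w^*$, we may assume that this norm is $1$.

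Apply Lemma \ref{dirichlet} to the number fields defined by the $K_j$, with the places above $S$ and a modulus of norm $R^{O(1)}$. We get $c\in Q(\sk)$, as close to $1$ in $Q(\cP^S)$ as we wish, with $\log\|g_j/c_j\|\le R^C$ for some constant $C\ge1$. Let $\tilde K\supset K$ and $\tilde\cP\supset\cP$ be formed with $\exp(R^C)$ in place of $R$. Then $cz=(cg^{-1})gz$ lies in $Z(\tilde\cP)\cap Z(\sk)=Z(\tilde K)$. Now apply Proposition \ref{key}, over $\tilde K$, to the group $N$ and the point $cx$ of the fibre over $cz$. We get $\gamma_1$ such that $\gamma=\gamma_1c$ satisfies the conditions imposed above and $\gamma x\in X(\tilde K)$. Thus $\log\Ht(\gamma x)\le R^{O(1)}$, which is again a contradiction.
\end{proof}

Say that $G$ is {\it $S$-isotropic} if each almost $k$-simple factor of $G^{\rm sc}$ is isotropic at some place of $S$.

\begin{thm}\label{main}
For each $n$ there is a constant $A$ with the following property. Let $k$ be a number field, $S$ a nonempty finite set of places, $(G,X)$ a pair of type $(n,B)$ over $k$, and $\{M_v\}\in X(\cA)$. Assume one of the following conditions.

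{\rm(i)} The group $G$ is semisimple, simply connected and $S$-isotropic, $X\simeq G/H$ with $H$ connected or finite commutative, and $\{M_v\}$ is orthogonal to $\Br X$.

{\rm(ii)} The set $S$ contains the archimedean places, $G$ is $S$-isotropic, the geometric stabilizers are connected, and $\{M_v\}$ is orthogonal to $\Br X$.

{\rm(iii)} The set $S$ contains the archimedean places, $G$ is $S$-isotropic, and $\{M_v\}$ lies in the \'etale Brauer--Manin set.

{\rm(iv)} The projection of $\{M_v\}$ lies in the closure of $X(k)$ in $X(\cA^S)$.

\noindent Let $\eps$ be a precision, and set
$$R=2|D_k|\,B\,\prod_{v\in S}q_v\,\prod_{v\notin S}\delta_v(M_v)/\eps_v .$$

{\rm(a)} If $\rho(X,S)=0$, which is automatic in case {\rm(i)}, then $\{M_v\}$ has an $\eps$-approximation $M\in X(k)$ with $\Ht(M)\le R^A$.

{\rm(b)} If $S$ contains the archimedean places, then $\{M_v\}$ has an $\eps$-approximation $M\in X(k)$ with $\log\Ht(M)\le R^A$.
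\end{thm}
\begin{proof}
Each of the first three conditions implies (iv). For (i) this is \cite{CTX}, Thms.~3.7 and 4.5. For (ii) it is \cite{BD}, Thm.~1.4, and for (iii) it is \cite{De}, Thm.~1.1.

Assume (iv). Set $\eps'_v=\eps_v$ for $v$ finite and $\eps'_v=\eps_v/9$ for $v$ archimedean. There is an $\eps'$-approximation $x\in X(k)$ of $\{M_v\}$ such that $\delta_v(x)\le2\delta_v(M_v)$ at the archimedean places outside $S$. Then $R(x,\eps')\le18^dR\le R^6$. An $\eps'$-approximation of $x$ is an $\eps$-approximation of $\{M_v\}$. So the result follows from Theorem \ref{orbit}.
\end{proof}

\begin{cor}\label{search}
Let $O$ be the ring of integers of $k$ and $S$ the set of archimedean places. Let ${\bf X}$ be a closed subscheme of the affine space $\xi_1\ne0$ over $O$, with generic fibre $X$. Assume that $(G,X)$ is of type $(n,B)$, with $E_j=\xi_1$, and that $\rho(X,S)=0$. Suppose that ${\bf X}(O)\ne\emptyset$, or that some point of $X(k_S)\times\prod_{v\notin S}{\bf X}(O_v)$ satisfies {\rm(i)}, {\rm(ii)} or {\rm(iii)}. Then there is $M\in{\bf X}(O)$ with $\Ht(M)\le(2|D_k|B)^{A}$, where $A$ depends only on $n$.
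\end{cor}
\begin{proof}
Take all $\eps_v=1$. We have $\delta_v=1$ on ${\bf X}(O_v)$, and $\prod_{v\in S}q_v\le2|D_k|$.
\end{proof}

\section{Small representations of a quadratic form by a quadratic form}\label{sec.quad}

Let $S$ contain the archimedean places. Let $f$ and $g$ be quadratic forms over $O_S$, nondegenerate over $k$, of ranks $m\ge3$ and $l\le m$, with coefficients of size at most $B$. Let ${\bf X}\subset\mathbb A^{ml}_{O_S}$ be the scheme of representations of $g$ by $f$, and let $X$ be its generic fibre. If $l=m$ and $X$ has points everywhere locally, we replace $X$ by one of its two components, obtained by fixing the determinant.

\begin{thm}\label{quad}
There is a constant $A$, depending only on $m$, with the following property. Let $\m$ be a nonzero ideal of $O_S$, and set $R=2|D_k|\,B\,{\rm N}\m\prod_{v\in S}q_v$.

{\rm(a)} Each orbit in ${\bf X}(O_S)$ of the principal congruence subgroup of level $\m$ of $SO(f)(O_S)$ contains a point of height at most $R^A$.

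{\rm(b)} Suppose that $f$ is isotropic at a place of $S$, and that $\{M_v\}\in X(k_S)\times\prod_{v\notin S}{\bf X}(O_v)$ is orthogonal to $\Br X$. Then there is $M\in{\bf X}(O_S)$, congruent to $\{M_v\}$ modulo $\m$, with $\Ht(M)\le R^A$. If the $M_v$ are primitive, $M$ may be chosen primitive.
\end{thm}
\begin{proof}
By Witt's theorem, $X$ is a homogeneous space of the semisimple group $SO(f)$. The pair is of type $(n,(2^dB)^C)$, with $n$ and $C$ depending only on $m$. So (a) follows from Theorem \ref{orbit}, with $\eps_v$ the absolute value of a generator of $\m O_v$. In (b), the theorems of \cite{CTX} for $Spin(f)$ give a representation with all the required properties except the height bound. These properties are preserved by the congruence subgroup, so (a) applies.
\end{proof}

\begin{rem}
For $O_S=\Z$, $\m=\Z$ and $l=m$, statement (a) gives Masser's conjecture on the equivalence of integral forms, which Li and Margulis \cite{LM} proved with an explicit exponent. Theorem \ref{quad} extends it to all number fields, with a single exponent, and to all codimensions.
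\end{rem}

\section{Lower bounds: some examples}\label{sec.ex}

The condition $\rho(X,S)=0$ cannot be weakened when $S$ contains the archimedean places. The counting argument below was used in \cite{GN} for norm-one tori.

\begin{prop}\label{sharp}
Let $S$ contain the archimedean places, and assume that $\rho(X,S)>0$. Let $x\in X(k)$ and $v_0\notin S$, and consider precisions with $\eps_v=1$ for $v\ne v_0$. There is $c>0$ with the following property. For all small $\eps_{v_0}$, there is $y\in X(k)$ with $\delta_v(y)=\delta_v(x)$ for all $v\notin S$, such that every $\eps$-approximation $M$ of $y$ satisfies $\log\Ht(M)\ge\eps_{v_0}^{-c}$.
\end{prop}
\begin{proof}
Identify $Z$ with $T_X$ so that the projection $p:X\to T_X$ sends $x$ to $1$. The conditions $\delta_v=\delta_v(x)$ define a compact open subset of $X(\cA^S)$. Let $\Theta$ be its set of rational points. It is stable under an $S$-arithmetic subgroup of $G(k)$. The image of this subgroup in $T_X(k)$ is $S$-arithmetic, and hence has rank $\rho(X,S)$ (\cite{PR}, \S5.4). So $p(\Theta)$ contains an infinite cyclic group, which we may take inside a small neighbourhood of $1$ in $T_X(k_{v_0})$.

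The logarithm shows that at least $\eps_{v_0}^{-c_1}$ balls of radius $O(\eps_{v_0})$ are needed to cover this cyclic group, for some $c_1>0$. The map $p$ is Lipschitz on compact subsets of $X(k_{v_0})$. So a subset of $\Theta$ which contains an $\eps$-approximation of each point of $\Theta$ has at least $\eps_{v_0}^{-c_1}$ images under $p$.

On the other hand, $p(\Theta)$ consists of $S'$-units of $T_X$ for some finite set $S'$. By Dirichlet's theorem, the points of $\Theta$ of height at most $h\geq 2$ have $O((\log h)^{c_2})$ images under $p$. The two estimates give the result.
\end{proof}

\begin{exa}
For $\rho>0$ the dependence on $B$ is exponential too. The equation $x^2-5^{2j+1}y^2=-1$ defines a torsor under a torus, with $\rho=1$ for $k=\Q$ and $S=\{\infty\}$. Its least solution in positive integers is given by $x+5^jy\sqrt5=(2+\sqrt5)^{5^j}$ (Lagarias \cite{La}). So $\log\Ht(M)\gg B^{1/2}$ for every integral point $M$.
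\end{exa}

\begin{exa}
A positive power of $|D_k|$ is needed in Corollary \ref{search}. Let $p\equiv3\bmod8$ be a prime, let $k=\Q(\sqrt{-p})$, and consider $x^2+y^2+z^2=-1$, for which $B=1$. This equation has integral solutions at the odd places. At the dyadic place, $(\omega,\omega^2,0)$ is a solution, where $\omega$ is a primitive cube root of unity. Here $\Br X=\Br k$ (\cite{CTX}, \S5.6), so there is an integral solution. Any such solution has a coordinate outside $\Z$, and so has height at least $p/4=|D_k|/4$.
\end{exa}

\begin{thebibliography}{99}

\bibitem{BMRT} M. Bate, B. Martin, G. R\"ohrle and R. Tange, {\it Closed orbits and uniform $S$-instability in geometric invariant theory}, Trans. Amer. Math. Soc. {\bf 365} (2013).

\bibitem{BV} E. Bombieri and J. Vaaler, {\it On Siegel's lemma}, Invent. math. {\bf 73} (1983).

\bibitem{BHC} A. Borel and Harish-Chandra, {\it Arithmetic subgroups of algebraic groups}, Ann. of Math. {\bf 75} (1962).

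\bibitem{Bo} M. Borovoi, {\it The Brauer--Manin obstructions for homogeneous spaces with connected or abelian stabilizer}, J. reine angew. Math. {\bf 473} (1996).

\bibitem{BD} M. Borovoi and C. Demarche, {\it Manin obstruction to strong approximation for homogeneous spaces}, Comment. Math. Helv. {\bf 88} (2013).

\bibitem{Cl} L. Clozel, {\it D\'emonstration de la conjecture $\tau$}, Invent. math. {\bf 151} (2003).

\bibitem{CTX} J.-L. Colliot-Th\'el\`ene and F. Xu, {\it Brauer--Manin obstruction for integral points of homogeneous spaces and representation by integral quadratic forms}, Compositio Math. {\bf 145} (2009).

\bibitem{CHH} M. Cowling, U. Haagerup and R. Howe, {\it Almost $L^2$ matrix coefficients}, J. reine angew. Math. {\bf 387} (1988).

\bibitem{DO} C. Daw and M. Orr, {\it Quantitative reduction theory and unlikely intersections}, Int. Math. Res. Not. (2022).

\bibitem{Dem} C. Demarche, {\it Obstructions de Brauer--Manin enti\`eres sur les espaces homog\`enes \`a stabilisateurs finis nilpotents}, Bull. Soc. Math. France {\bf 145} (2017).

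\bibitem{De} J. L. Demeio, {\it The \'etale Brauer--Manin obstruction to strong approximation on homogeneous spaces}, arXiv:2008.00570.

\bibitem{Di} R. Dietmann, {\it Small solutions of quadratic Diophantine equations}, Proc. London Math. Soc. {\bf 86} (2003).

\bibitem{DS} L. van den Dries and K. Schmidt, {\it Bounds in the theory of polynomial rings over fields. A nonstandard approach}, Invent. math. {\bf 76} (1984).

\bibitem{EMMV} M. Einsiedler, G. Margulis, A. Mohammadi and A. Venkatesh, {\it Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc. {\bf 33} (2020).

\bibitem{GGN} A. Ghosh, A. Gorodnik and A. Nevo, {\it Diophantine approximation and automorphic spectrum}, Int. Math. Res. Not. (2013).

\bibitem{GMO} A. Gorodnik, F. Maucourant and H. Oh, {\it Manin's and Peyre's conjectures on rational points and adelic mixing}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 41} (2008).

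\bibitem{GN} A. Gorodnik and A. Nevo, {\it Lifting, restricting and sifting integral points on affine homogeneous varieties}, Compositio Math. {\bf 148} (2012).

\bibitem{GS} F. Grunewald and D. Segal, {\it Some general algorithms. I: Arithmetic groups}, Ann. of Math. {\bf 112} (1980).

\bibitem{Ke} G. Kempf, {\it Instability in invariant theory}, Ann. of Math. {\bf 108} (1978).

\bibitem{Ko} R. Kottwitz, {\it Tamagawa numbers}, Ann. of Math. {\bf 127} (1988).

\bibitem{La} J. C. Lagarias, {\it On the computational complexity of determining the solvability or unsolvability of the equation $X^2-DY^2=-1$}, Trans. Amer. Math. Soc. {\bf 260} (1980).

\bibitem{LM} H. Li and G. Margulis, {\it Effective estimates on integral quadratic forms: Masser's conjecture, generators of orthogonal groups, and bounds in reduction theory}, Geom. Funct. Anal. {\bf 26} (2016).

\bibitem{MST} A. Mohammadi, A. Salehi Golsefidy and F. Thilmany, {\it Diameter of homogeneous spaces: an effective account}, arXiv:1811.06253.

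\bibitem{Ne} A. Nevo, {\it Spectral transfer and pointwise ergodic theorems for semi-simple Kazhdan groups}, Math. Res. Lett. {\bf 5} (1998).

\bibitem{Oh} H. Oh, {\it Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. {\bf 113} (2002).

\bibitem{PR} V. Platonov and A. Rapinchuk, {\it Algebraic groups and number theory}, Academic Press, 1994.

\end{thebibliography}

\end{document}
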